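# Quantized bubbling rates at the singularities of axially symmetric harmonic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study axially symmetric minimizers of the relaxed Dirichlet energy from the 3-ball to the 2-sphere. Hardt, Lin and Poon proved in 1992 that such a map has finitely many singular points, all of degree zero, and that singular points do occur. We determine the asymptotics at every one of them. The map concentrates a single harmonic sphere along the axis, at a signed scale asymptotic either to $\pm2e^{-1}z\,e^{-\sqrt{|\log|z||}}$ or to $c\,z^\ell|\log|z||^{-\ell/(\ell-1)}$ with an integer $\ell\ge2$. The first law occurs and is generic. These are the stable and the quantized blow-up laws of corotational wave maps, including the constant $2e^{-1}$.

## 1. Introduction

### 1.1. Relaxed energy problem

Let $\mathbb B$ be the unit ball of $\mathbb R^3$. The singularities of maps $u:\mathbb B\to\mathbb S^2$ minimizing $\int|\nabla u|^2$ are well understood. They are isolated [SU], and at each of them $u$ is asymptotic to $x/|x|$ up to an orthogonal transformation [BCL, Si].

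Such singularities may appear even when the boundary map has degree zero [HL]. In the search for continuous harmonic extensions, Bethuel, Brezis and Coron [BBC] introduced the *relaxed energy*
$$\int_{\mathbb B}|\nabla u|^2+8\pi\Sigma(u),\tag{1.1}$$
where $\Sigma(u)$ is the length of a minimal connection between the topological singularities of $u$.

### 1.2. Axial symmetry

In cylindrical coordinates, an axially symmetric map has the form
$$u=(\sin\varphi\cos\theta,\ \sin\varphi\sin\theta,\ \cos\varphi),\qquad\varphi=\varphi(r,z).$$
Its Dirichlet energy is $2\pi E(\varphi)$. The functional $E$ and the harmonic map equation are
$$E(\varphi)=\int\Big(|\nabla\varphi|^2+\frac{\sin^2\varphi}{r^2}\Big)r\,dr\,dz,\qquad\varphi_{rr}+\frac{\varphi_r}r+\varphi_{zz}=\frac{\sin2\varphi}{2r^2}.\tag{1.2}$$
If $E(\varphi)<\infty$, then $\varphi(0,z)\in\pi\mathbb Z$ for almost every $z$.

Throughout, the boundary map is smooth, axially symmetric and of degree zero. After a reflection of the target, it sends both poles to $-e_3$. Then (1.1) equals
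$$2\pi\big(E(\varphi)+4\,|\{z:\cos\varphi(0,z)=1\}|\big);\tag{1.3}$$
see [HLP] and [DWW, Section 2].

### 1.3. The bubble

Set $D=\varphi_r+r^{-1}\sin\varphi$. On each horizontal slice of finite energy we have the Bogomol'nyi identity
$$\int_0^R\Big(\varphi_r^2+\frac{\sin^2\varphi}{r^2}\Big)r\,dr=\int_0^RD^2\,r\,dr+2\cos\varphi(R,z)-2\cos\varphi(0,z).\tag{1.4}$$
Minimizing (1.3) is therefore the same as minimizing
$$\mathcal E(\varphi)=\int(D^2+\varphi_z^2)\,r\,dr\,dz$$
among functions of finite energy, with no condition on the axis. The functional $\mathcal E$ vanishes on the bubbles
$$Q_\lambda(r)=2\arctan(\lambda/r),\qquad\lambda\in\mathbb R.$$

### 1.4. Concentration of $Q$

Hardt, Lin and Poon [HLP] developed the regularity theory of (1.3) and found singular minimizers; see also [DW]. These are the standard examples of stationary harmonic maps with a constant tangent map at a singular point [Lin]. Martinazzi [Ma] studied higher winding numbers, and Dai, Wang and Wang [DWW] recently extended the finiteness of the singular set to that case.

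These works do not describe how the singularity forms. The rescaled energy concentrates on the axis, so Simon's asymptotic theory [Si] does not apply. To our knowledge, not even a polynomial bound for $|\nabla u|$ was known. Such a bound fails for general stationary maps: Jiang, Li and Yu [JLY] construct examples, into specially chosen smooth targets, whose bubble scale vanishes to infinite order.

More is known when $Q$ concentrates in time. For corotational wave maps, Raphaël and Rodnianski [RR] constructed a stable regime, whose sharp rate $2e^{-1}(T-t)e^{-\sqrt{|\log(T-t)|}}$ is due to Kim [Ki]. Jeong [Je] constructed smooth solutions with the rates $c(T-t)^\ell|\log(T-t)|^{-\ell/(\ell-1)}$. Discrete families of rates also appear for the heat flow [BHK, RS] and for Schrödinger maps [JXYZ]. The rigorous constructions just listed start from prepared data.

### 1.5. Main theorem

We first recall the known result.

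**Theorem 1.1** (Hardt–Lin–Poon [HLP]). *The functional (1.3) attains its minimum for the given boundary values. Every minimizer has $\Sigma(u)=0$ and is smooth in $\mathbb B$ outside finitely many points of the axis, each of degree zero. In particular, $u=-e_3$ at the regular points of the axis.*

Our main theorem applies to every singular point of every minimizer.

**Theorem 1.2** (Classification of the singularities). *Let $u$ be a minimizer of (1.3), and translate one of its interior singular points to the origin. After adding a multiple of $2\pi$ to $\varphi$, we have near the origin*
$$\varphi=2\arctan(f/r),$$
*with $f$ continuous up to the axis. The scale $\lambda(z)=f(0,z)$ satisfies $|\nabla u|(0,z)=2\sqrt2/|\lambda(z)|$ for $z\neq0$. For each $R$, we have $f(r,z)/\lambda(z)\to1$ as $z\to0$, uniformly in $r\le R|\lambda(z)|$.*

*Write $x=(r,z)$ and $\tau=|\log|x||$. There is an integer $\ell\ge1$, the order of the singularity, such that the following holds as $x\to0$.*

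*(i) If $\ell=1$, then with one fixed sign*
$$\lambda(z)=\pm\frac2e\,z\,e^{-\sqrt\tau}\big(1+O(\tau^{-1/4})\big),\qquad f(x)=\pm\frac2e\,e^{-\sqrt\tau}\big(z+O(|x|\tau^{-1/4})\big).$$

*(ii) If $\ell\ge2$, then for some $a_*\ne0$*
$$\lambda(z)=-\frac{2a_*}{\ell(\ell-1)^2}\,\frac{z^\ell}{\tau^{\ell/(\ell-1)}}\big(1+O(\tau^{-1/4})\big),\qquad f(x)=\frac{a_*}{\tau^{1/(\ell-1)}}\big(P_\ell(x)+O(|x|^\ell\tau^{-1/4})\big).$$
*Here $P_\ell=r^2z^{\ell-2}+\cdots$ is the polynomial defined in Section 2.2.*

**Theorem 1.3** (The first law is generic and occurs). *Let $(\phi_t)$ be a one-parameter family of boundary angles as in Section 1.2, with $\phi_t\le\phi_{t'}$ and $\phi_t\not\equiv\phi_{t'}$ for $t<t'$. For all but countably many $t$, every singular point of every minimizer with boundary angle $\phi_t$ has order one.*

*For the family $\phi_t=2\arctan(b(z+t)/r)$, $|t|\le1/4$, with $b>0$ small, every minimizer has a singular point.*

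*Remark 1.1 (Comparison with wave maps).* Replacing $\varphi_{zz}$ by $-\varphi_{tt}$ in (1.2) gives the corotational wave map equation. Law (i) is that of [RR, Ki], and the laws (ii) are those of [Je]. In the elliptic problem the list is exhaustive.

*Remark 1.2 (The exceptional orders).* We prove that the laws (ii) are the only alternatives to (i) and that they are not generic. We do not prove that they are attained by minimizers.

### 1.6. Notation

We work in the half-plane $r>0$, and $B_s$ is the half-disc $\{r>0,\ |x|<s\}$. The *trace* of a function is its restriction to the axis. A smooth function even in $r$ is also viewed as a function on $\mathbb R^4\times\mathbb R$, where the Laplacian is
$$\Delta_5=\partial_r^2+3r^{-1}\partial_r+\partial_z^2.$$
Implicit constants in Sections 2, 3.2 and 3.4–3.6 do not depend on the minimizer. Elsewhere they may.

### 1.7. Strategy of the proof

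We use the local scale $f=r\tan(\varphi/2)$ as the unknown, as in the numerical study [LS] of wave maps. Bubbles become constants, so $f$ obeys a maximum principle. Away from the core $r\lesssim|\lambda|$, it solves a linear equation up to very small errors. If $r^2h$ is the part of the linear solution with zero trace, the core imposes, roughly, the modulation equation
$$\lambda''\log\frac{|z|}{|\lambda|}-\frac{\lambda'^2}{2\lambda}\approx-2h(0,z).\tag{1.5}$$

We have no a priori control of the derivatives of $\lambda$, and no lower bound for $|\lambda|$. We therefore justify (1.5) by comparison. An energy comparison, which tolerates zeros of $\lambda$, gives (1.5) without its second term. This identifies the blow-up limits of $f$ and yields (ii). For $\ell=1$ the second term matters, and we capture it with barriers in a thin tube. A valence bound for an associated quasiregular map excludes infinite order.

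Several tools come from earlier work.

- Replacement followed by analytic continuation is from [HLP], and truncation by bubbles is used in [DWW].
- Slices are selected by a maximal function as in [Lin].
- Barriers near $Q$ go back to [CDY]. Our corrector $T$ represents the first generalized kernel element of the linearized operator, as used in [RR, RS, Je].
- The growth dichotomy follows [Si], and the use of monotone families follows [Mo].

**Organization of the paper.** Section 2 constructs the outer and inner profiles. Section 3 isolates the bubble and proves the two modulation equations. Section 4 proves Theorems 1.2 and 1.3. Appendix A shows that the order is finite.

## 2. Construction of the profiles

### 2.1. The equation for the scale

Let $\varphi=2\arctan(f/r)$ and $\sigma=r^2+f^2$. Then $D=2rf_r/\sigma$ and $\varphi_z=2rf_z/\sigma$, so
$$\mathcal E=4\int\frac{r^3|\nabla f|^2}{\sigma^2}\,dr\,dz.\tag{2.1}$$
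With $\mathcal L=\partial_r^2-r^{-1}\partial_r+\partial_z^2$, equation (1.2) becomes
$$\mathcal N(f):=\Delta_5f-\frac{4rf_r+2f|\nabla f|^2}\sigma=\mathcal Lf+\frac{4f^2f_r}{r\sigma}-\frac{2f|\nabla f|^2}\sigma=0.\tag{2.2}$$

### 2.2. Outer profiles

Direct computation gives
$$\mathcal L(r^2h)=r^2\Delta_5h,\qquad\mathcal L|x|^\alpha=\alpha(\alpha-1)|x|^{\alpha-2},\qquad\mathcal Lr^{-2}=8r^{-4}.\tag{2.3}$$
Set $P_1=z$. For $j\ge2$, let $P_j/r^2$ be the homogeneous $\Delta_5$-harmonic polynomial in $(r^2,z)$ with trace $z^{j-2}$. Then $\mathcal LP_j=0$.

For $j\ge2$ there is also a solution with trace $z^j$, of the form
$$\widehat P_j=(\text{homogeneous polynomial of degree }j)-\tfrac12j(j-1)P_j\log r.\tag{2.4}$$
Indeed, $\mathcal L(z^j-\frac12j(j-1)P_j\log r)$ is a polynomial in $(r^2,z)$ divisible by $r^2$. It can be removed using
$$\mathcal L(r^{2i}z^m)=4i(i-1)r^{2i-2}z^m+m(m-1)r^{2i}z^{m-2},\qquad i\ge2.$$
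In particular $\widehat P_2=z^2-r^2\log r$.

Finally, put $\xi_\pm=(|x|\pm z)/2$ and
$$Y=\xi_+\log\xi_+-\xi_-\log\xi_-.$$
Since $\mathcal L\xi_\pm=0$ and $|\nabla\xi_\pm|^2=\xi_\pm/|x|$, we have $\mathcal LY=0$. The function $Y$ is odd in $z$, has trace $z\log|z|$, and satisfies $Y(sx)=sY(x)+zs\log s$. For $z\in[\frac12,2]$ and small $r$,
$$Y=z\log z+\frac{r^2}{4z}\big(1+2\log2z-2\log r\big)+O(r^3).\tag{2.5}$$

**Lemma 2.1** (The outer operator).

*(i) The Dirichlet problem for $\mathcal L$ in $B_1$, with continuous data on the whole boundary including the axis, has a unique continuous solution. The maximum principle holds.*

*Let now $V\in C(\overline B_1)$, $\mathcal LV=0$ and $|V|\le1$.*

*(ii) If $V$ has zero trace, then $V=r^2h$ with $\Delta_5h=0$ and $\|h\|_{C^k(B_s)}\le C_{k,s}$ for $s<1$. Consequently there are coefficients $|a_j|\le C_j$ with*
$$\Big|V-\sum_{2\le j\le n}a_jP_j\Big|\le C_n|x|^{n+1}\qquad(n\ge1).$$

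*(iii) If $V(0,z)\le\nu(z)$ and $\|\nu\|_{C^4}\le1$, then for $r\le\frac12$*
$$V(r,0)\le\nu(0)-\tfrac12\nu''(0)r^2\log r+Cr^2.$$

*Proof.* (i) Use Perron's method. By (2.3), $|x-p|^{1/2}$ is a barrier at a point $p$ of the axis.

(ii) Comparison with translates of $\widehat P_2$ on small half-discs gives $V=O(r^2|\log r|)$ locally. Thus $h=V/r^2$ is harmonic off a line in $\mathbb R^5$ and grows at most logarithmically near it. The line is removable, and interior estimates apply.

(iii) Subtract from $V$ the solution
$$\nu(0)+\nu'(0)z+\tfrac12\nu''(0)\widehat P_2+\tfrac16\nu'''(0)\widehat P_3+\widehat P_4.$$
The difference $W$ is bounded and has nonpositive trace. It lies below the solution with boundary values $W_+$, which is $O(r^2)$ by (ii). ∎

### 2.3. Inner profiles

Let $T$ be the smooth even solution of
$$T''+\Big(\frac3y-\frac{4y}{1+y^2}\Big)T'=1,\qquad T(0)=0.$$
Explicitly,
$$T'(y)=\frac{(1+y^2)^2}{2y^3}\Big(\log(1+y^2)-\frac{y^2}{1+y^2}\Big).$$
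Hence $|(y\partial_y)^kT|\lesssim y^2\log(2+y)$, and $T=\frac12y^2(\log y-1)+O(\log^2y)$ as $y\to\infty$.

**Lemma 2.2** (Barriers in a thin tube). *Fix $C_0$. Let $\beta>0$ be small, $L=|\log\beta|$ and $r_1=\beta^{1/20}$. Let $\mu(z)$ be smooth on an interval, with $\beta/C_0\le\mu\le C_0\beta$ and $|\mu^{(k)}|\le\beta L^{C_0}$ for $k\le4$. Define*
$$G_\pm[\mu]=\mu-(\mu''\pm\beta L^{-4})\,\mu^2T(r/\mu)+\frac{\mu'^2}{4\mu}r^2,\qquad q[\mu]=\frac12\mu''(\log\mu+1)+\frac{\mu'^2}{4\mu}.$$
*For $r\le r_1$ we have*
$$\pm\mathcal N(G_\pm)<0,\qquad|G_\pm-\mu|\le\beta^{12/11},\qquad\partial_sG_\pm[\mu+s]\big|_{s=0}\ge\tfrac12.$$
*At $r=r_1$,*
$$G_\pm=\mu-\tfrac12\mu''r^2\log r+r^2\big(q[\mu]+O(\beta L^{-3})\big).\tag{2.6}$$

*Proof.* Let $\Gamma=G_\pm-\mu$ and $\sigma_\mu=r^2+\mu^2$. The bounds on $T$ give
$$|\Gamma|+|\Gamma_z|+|\Gamma_{zz}|+r|\Gamma_r|+\beta|\partial_s\Gamma|\le\beta L^Cr^2.$$
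By the definition of $T$,
$$\Gamma_{rr}+\Big(\frac3r-\frac{4r}{\sigma_\mu}\Big)\Gamma_r=-\mu''\mp\beta L^{-4}+\frac{2\mu\mu'^2}{\sigma_\mu}.$$
With $G=G_\pm$ and $\sigma_G=r^2+G^2$, it follows that
$$\mathcal N(G)=\mp\beta L^{-4}+\Gamma_{zz}+4r\Gamma_r\Big(\frac1{\sigma_\mu}-\frac1{\sigma_G}\Big)+\Big(\frac{2\mu\mu'^2}{\sigma_\mu}-\frac{2G|\nabla G|^2}{\sigma_G}\Big).$$
Each of the last three terms is $O(\beta L^{C}r^2)=o(\beta L^{-4})$. Formula (2.6) follows from the expansion of $T$ at infinity. ∎

## 3. The minimizers near a singular point

We call a finite energy function a *minimizer* on a domain if it minimizes $\mathcal E$ for its boundary values in $r>0$. This property is preserved by restriction, scaling, translation and reflection in $z$, and by $\varphi\mapsto-\varphi$. The bubbles are minimizers. Every minimizer solves (1.2) in $r>0$ and is analytic there.

From now on, $\varphi$ is obtained by these operations from a minimizer of Theorem 1.1. Axially symmetric inner variations preserve $\Sigma(u)=0$. Averaging over rotations then shows that $u$ is stationary. We use two standard consequences.

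- For $p$ on the axis, $s^{-1}E(\varphi;p+B_s)$ is nondecreasing. Its increments are the integrals of $2|x-p|^{-1}|\partial_{|x-p|}\varphi|^2\,r\,dr\,dz$.
- If this quantity is below an absolute constant, then $u$ is smooth in the ball of radius $s/2$, with scale invariant bounds on all derivatives [Ev].

### 3.1. Comparison

**Lemma 3.1.** *Let $\Omega$ be a bounded open set at positive distance from the part of the boundary of the domain that lies in $r>0$. Let $\psi$ have finite energy, be continuous in $r>0$, and satisfy $\varphi\le\psi$ on $\partial\Omega\cap\{r>0\}$. Put $U=\Omega\cap\{\varphi>\psi\}$. Then*
$$\mathcal E(\varphi;U)\le\mathcal E(\psi;U).$$
*If $\psi$ is also a minimizer, then $U=\emptyset$.*

*Proof.* Replace $\varphi$ by $\psi$ on $U$. This gives the inequality. If $\psi$ is a minimizer, the reverse inequality holds too, so the modified function is a minimizer. It is analytic and agrees with $\varphi$ on an open set, hence everywhere. ∎

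Taking $\psi=Q_c$, we see that $f$ satisfies the maximum and minimum principles, with no boundary condition on the axis.

### 3.2. Good slices

**Lemma 3.2.** *There is $\eta_0>0$ with the following property. Let $\varphi$ be defined near $\{r\le R,\ |z-z_0|\le R\}$. Let $(0,z_0)$ be a regular point, and let $|\varphi(R/2,z_0)|\le\pi/2$. Put $e(z)=\int_0^R(D^2+\varphi_z^2)\,r\,dr$ and assume*
$$\frac1{2s}\int_{z_0-s}^{z_0+s}e\le\eta\le\eta_0\qquad(0<s\le R).$$
*Then, for $0<r\le R/2$, we have $|\varphi(r,z_0)|<\pi$ and $|f(r,z_0)-f(0,z_0)|\lesssim\sqrt\eta\,r$.*

*Proof.* Let $r_*\le R/2$ be the largest radius with $|\varphi(r_*,z_0)|=\pi/2$. On $[r_*,R/2]$ we have $\sigma\le2r^2$, hence $|f_r|\le r|D|$. By continuity $e(z_0)\le\eta$, so Cauchy–Schwarz gives $|f(r,z_0)-f(r_*,z_0)|\le\sqrt\eta\,r$ there.

For $r\le r_*$, normalize $r_*=1$, $z_0=0$ and $\varphi(1,0)=\pi/2$. On $\{r<2,\ |z|<2\}$ we have $\mathcal E\le4\eta$, and $E\le16+4\eta$ by (1.4). Along any sequence with $\eta\to0$, the functions $\varphi$ therefore converge smoothly off the axis to $Q_1$.

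By (1.4) again, the energy in $\{r<\delta,\ |z-z_1|<\delta\}$ is at most $C\delta^3+o(1)$. Small energy regularity makes the convergence of $u$ smooth across the axis.

Thus, for small $\eta$, we have $|\varphi|<\pi$ and $f$ is $C^2$-close to $1$ on $\{r\le\frac32,\ |z|\le\frac32\}\subset\mathbb R^5$. We read (2.2) as a linear equation with bounded drift. The interior gradient estimate and (2.1) give $|\nabla f(r,0)|\lesssim\sqrt\eta$ for $r\le1$. ∎

### 3.3. Decomposition at a singular point

The concentration on the axis described here goes back to [HLP]. We need a pointwise form.

**Proposition 3.3.** *Let $0$ be a singular point. After adding a multiple of $2\pi$, we have $|\varphi|<\pi$ in some $B_{\rho_0}$, and $f=o(|x|)$. Moreover, $f$ is smooth on the punctured ball of $\mathbb R^5$, and for $z\ne0$ we have $\lambda(z)\ne0$ and $|\nabla u|(0,z)=2\sqrt2/|\lambda(z)|$.*

*Proof.* **Step 1:** *Tangent maps.* Let $\rho_n\to0$ and $\varphi_n=\varphi(\rho_n\,\cdot)$. Then $E(\varphi_n;B_s)\to\Theta s$ with $\Theta>0$. On the two half-axes, $\varphi_n$ equals fixed odd multiples $m_\pm\pi$ of $\pi$.

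Monotonicity and interior estimates give $|\nabla\varphi_n|\lesssim1/r$ locally. The energy of a slice is at least $2\int|\sin\varphi_n||\partial_r\varphi_n|\,dr$, so $\varphi_n$ is bounded on some slice. Hence $|\varphi_n|\lesssim\log(2/r)$ in $B_1$.

A subsequence converges smoothly in $r>0$ to a $0$-homogeneous solution $\varphi_\infty$ of locally finite energy. Let $\vartheta$ be the polar angle. In the variable $\log\tan(\vartheta/2)$, the limit solves the pendulum equation. So either it is a constant in $\pi\mathbb Z$, or
$$\varphi_\infty=j\pi\pm2\arctan\big(c\tan(\vartheta/2)\big),\quad c>0,\qquad E(\varphi_\infty;B_1)=4.$$

Define integers $n_\pm$ by $n_\pm\pi=|m_\pm\pi-\varphi_\infty(0,\pm1)|$. Let $\mathfrak m$ be the limit of the energy measures, and $\mathfrak m_\infty$ the energy measure of $\varphi_\infty$. The same slice bound gives
$$\mathfrak m\ge\mathfrak m_\infty+4n_+\mathcal H^1|_{\{r=0,\,z>0\}}+4n_-\mathcal H^1|_{\{r=0,\,z<0\}}.\tag{3.1}$$

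**Step 2:** *There is exactly one bubble.* For small $\delta$, consider in $\overline B_1$ the sets
$$K_0=\{r\le1-\delta-|z|\},\qquad K_1=\{r\le|z|-1+\delta\}\cup\{|x|=1\}.$$
Let $d_i$ be the distance to $K_i$. We use the competitor
$$\varphi_\infty+\frac{d_0}{d_0+d_1}(\varphi_n-\varphi_\infty).$$
Its energy in $K_1$ is $O(\delta)$ by monotonicity. Outside $K_0\cup K_1$, the variable $r$ is comparable to the distance from the two points $(0,\pm(1-\delta))$. There the energy density is at most $C_\delta r^{-2}\log^2(2/r)$, which is integrable against $r\,dr\,dz$. Dominated convergence, (1.3) and $\delta\to0$ yield
$$\Theta\le E(\varphi_\infty;B_1)+4\,\#\{\pm:\ n_\pm\text{ is odd}\}.$$
Therefore $n_\pm\in\{0,1\}$, and (3.1) is an equality in $|x|<1$.

Test stationarity with the vector field $\chi(|x|)e_3$. The radial derivatives tend to zero in $L^2_{\rm loc}$, so
$$\int\chi'(|x|)\cos\vartheta\,d\mathfrak m=0.$$
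If $\varphi_\infty$ were nonconstant, exactly one of $n_\pm$ would equal $1$. Per unit radius, the axis would contribute $\pm4$ to $\int\cos\vartheta\,d\mathfrak m$, and $\mathfrak m_\infty$ strictly less than $4$ in absolute value. This is impossible.

So $\varphi_\infty$ is constant and $n_+=n_-$. Since $\Theta>0$, we get $n_\pm=1$ and $\varphi_\infty\in2\pi\mathbb Z$. Normalize $\varphi_\infty=0$.

**Step 3:** *Pointwise bound.* On $\{r<\frac12,\ |z|<\frac12\}$ we have $E(\varphi_n)\to4$, hence $\mathcal E(\varphi_n)\to0$ by (1.4). By the maximal function inequality, there are $z_n^\pm$ with $\pm z_n^\pm\in(\frac18,\frac14)$ at which Lemma 3.2 applies with $R=\frac14$ and $\eta\to0$.

Thus $|\varphi_n|\le Q_{c_n}$, with $c_n\to0$, on the three off-axis sides of $\{r<\frac18,\ z_n^-<z<z_n^+\}$. Lemma 3.1 gives the same bound inside. In particular $|\varphi|<\pi$ near $0$, so the normalization does not depend on the subsequence. Hence $f=o(|x|)$.

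Near a regular point of the axis, $\varphi=\pm(\pi-r\psi)$ with $\psi$ smooth and even in $r$. Then $f=\pm r\cot(r\psi/2)$. Since $f$ is bounded, $\psi(0,z)\ne0$. The remaining claims follow, because $|\nabla u|^2=2\psi^2$ on the axis. ∎

### 3.4. Control of the neck

We say that $f$ is *$b$-small* if it is continuous on $\overline B_8$ and $|f|\le b$ there, with $b$ below a small absolute constant. In this subsection and the next, $L=|\log b|$.

**Lemma 3.4.** *Let $f$ be $b$-small, $1\le a\le6$ and $b/L\le\beta\le b$. Assume $|f|\le\beta$ on $\{r\le L^{-1/2},\ |z|\le a+1\}$. Then, for $r\le b^{2/3}$ and $|z|,|z'|\le a$,*
$$|f(r,z)-\lambda(z')|\lesssim\beta\big(|z-z'|^{1/2}+b^{1/6}\big).$$

*Proof.* Let
$$g=\beta\max\{0,\ 2L^{1/2}r-1,\ 2(|z|-a)-1\}.$$
On the cylinder of the hypothesis, the energy (2.1) of $g$ is $O(\beta^2L)$. Lemma 3.1, applied to $\pm f$ and $g$, gives
$$\mathcal E\big(\varphi;\{r\le\tfrac12L^{-1/2},\ |z|\le a+\tfrac12\}\big)\lesssim\beta^2L.$$
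For $r\ge b^{2/3}$ the weight in (2.1) is comparable to $1/r$. So there is $\bar r\in[b^{2/3},b^{1/2}]$ with $\int f_z(\bar r,z)^2dz\lesssim\beta^2$. On this line,
$$|f(\bar r,z)-f(\bar r,z')|\lesssim\beta|z-z'|^{1/2}.$$

Apply Lemma 3.2 with $R=\frac12L^{-1/2}$ and $\eta=b^{3/2}$. Its hypotheses hold for all $|z_0|\le a+\frac14$ outside a set of measure $O(\beta^2Lb^{-3/2})\le b^{1/3}$. On these slices,
$$|f(r,z_0)-f(\bar r,z_0)|\lesssim b^{5/4}\le\beta b^{1/6}\qquad(r\le\bar r).$$
Each $z\in[-a,a]$ lies between two such slices at distance $O(b^{1/3})$. The maximum principle between them gives $|f(r,z)-f(\bar r,z)|\lesssim\beta b^{1/6}$ for all $r\le\bar r$. ∎

### 3.5. Modulation equation

**Proposition 3.5.** *Let $f$ be $b$-small. Put $\Lambda=\max_{|z|\le4}|\lambda|$ and $\beta=\Lambda+b/L$. Let $F$ solve $\mathcal LF=0$ in $B_4$, with $F=f$ on the whole boundary.*

*(i) For $p=(0,z_0)$ with $|z_0|\le4$, we have on $B_4$*
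$$|f(x)-f(p)|\lesssim b\big(|x-p|^{1/2}+b^{1/6}\big),\qquad|f-F|\lesssim b^{7/6}.\tag{3.2}$$

*(ii) There is a solution $H=r^2h$ of $\mathcal LH=0$ with zero trace and $|F-H|\le\Lambda$ on $B_4$. If $\mu_0$ solves*
$$L\mu_0''=-2h(0,z),\qquad\mu_0(\pm1)=\lambda(\pm1),$$
*then $|\lambda-\mu_0|\lesssim\beta L^{-1/4}$ on $[-1,1]$.*

*Proof.* **Step 1:** *Proof of (i).* For $r\ge b^{2/3}$ we have $|\varphi|\le2b/r$. Interior estimates for (1.2) give $|\nabla f|\lesssim b/r$ in $B_6$. Hence $|\mathcal Lf|\lesssim b^3r^{-4}$ there, by (2.2).

On $\{r>b^{2/3},\ |x-p|<1\}$, compare $\pm(f-f(p))$ with
$$Cb\big(|x-p|^{1/2}+b^{1/6}\big)-C'b^3r^{-2}.$$
By (2.3) and Lemma 3.4, this proves the first bound. The maximum principle transfers that bound to $F$. So $|f-F|\lesssim b^{7/6}$ for $r\le b^{2/3}$. The barrier $Cb^{7/6}-C'b^3r^{-2}$ extends this to $B_4$.

**Step 2:** *Expansion near the axis.* Let $F_0$ solve $\mathcal LF_0=0$ in $B_4$ with boundary values $\lambda(z)$, and set $H=F-F_0$. Then $|F_0|\le\Lambda$. By Lemma 2.1, $h$ and its derivatives are $O(b)$ in $B_{7/2}$.

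It follows that $|f|\lesssim\beta$ on $\{r\le L^{-1/2},\ |z|\le3\}$. Lemma 3.4 now gives $|\lambda(z)-\lambda(z')|\lesssim\beta(|z-z'|^{1/2}+b^{1/6})$ on $[-2,2]$. The barrier $|x-p|^{1/2}$ yields $|F_0(r,z)-\lambda(z)|\lesssim\beta(r^{1/2}+b^{1/6})$ for $|z|\le1$. Therefore
$$f=\lambda(z)+h(0,z)r^2+O(\beta L^{-1/4})\quad\text{on }Z=\{r\le L^{-1/2},\ |z|\le1\}.\tag{3.3}$$

**Step 3:** *A competitor.* Let $\delta=KL^{-1/4}$, with $K$ a large constant. By symmetry, it suffices to rule out $\max(\lambda-\mu_0)>2\delta\beta$. Suppose this holds, and put
$$\mu=\mu_0+\delta\beta(1-z^2)+t.$$
The values of $t$ for which $\max(\lambda-\mu)\in[\frac14\delta\beta,\frac12\delta\beta]$ form an interval of length $\frac14\delta\beta$, and they satisfy $t\ge\frac12\delta\beta$. Averaging over this interval, we choose $t$ with
$$\int_{-1}^1\log_+(\beta/|\mu|)\,dz\lesssim\log L.\tag{3.4}$$
Note that $\|\mu\|_{C^4}\lesssim\beta$.

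Let $r_*=bL$ and
$$S(r)=\int_0^rs\log_+(s/r_*)\,ds,\qquad g=\mu-\mu''S.$$
On $Z$ we have $S=\frac12Lr^2+O(L^{-1/2})$ and $S\lesssim Lr^2$. For $r>r_*$ we have $\mathcal Lg=-\mu''''S$. If $K$ is large, (3.3) gives
$$\big|f-g-(\lambda-\mu-\delta\beta Lr^2)\big|\le\delta\beta/16\quad\text{on }Z.$$

Thus $v=(f-g)_+$ vanishes on the three off-axis sides of $Z$, and $v\le\beta$. On the slice where $\lambda-\mu$ is maximal, $v\ge\delta\beta/8$ for $r\le1/L$. Integrating $v_z^2$ along vertical lines, we obtain on $Z'=Z\cap\{r>r_*\}$
$$\int_{Z'}\frac{|\nabla v|^2}r\gtrsim L\delta^2\beta^2\ge L^{1/2}\beta^2.\tag{3.5}$$

**Step 4:** *Energy comparison.* On $Z'$ we have $r^3/(r^2+f^2)^2\ge(1-2L^{-2})/r$, and $\int_{Z'}|\nabla g|^2/r\lesssim\beta^2L$. Since $r_*\le L^2\beta$, (3.4) bounds the energy of $g$ in $r<r_*$ by $C\beta^2\log L$. Lemma 3.1 therefore gives
$$\int_{Z'}\frac{|\nabla v|^2+2\nabla v\cdot\nabla g}r=\int_{Z'\cap\{v>0\}}\frac{|\nabla f|^2-|\nabla g|^2}r\le C\beta^2\log L.$$
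Since $g_r=0$ at $r=r_*$, integration by parts yields
$$\int_{Z'}\frac{\nabla v\cdot\nabla g}r=-\int_{Z'}\frac{v\,\mathcal Lg}r=O(\beta^2).$$
This contradicts (3.5) for large $L$. ∎

### 3.6. Improved modulation equation

**Proposition 3.6.** *Let $\beta$ and $\omega$ be small, and put*
$$L=|\log\beta|,\qquad\gamma=\frac1{2(L+\log2-1)}.$$
*Let $f$ be continuous on $\overline B_8$ and smooth away from the origin. Assume $\omega\ge L^{-2}$ and*
$$|f-\beta(z+\gamma Y)|\le\beta\omega\quad\text{on }B_8.$$
*Then there is an affine function $A=O(\omega)$ with*
$$|\lambda(z)/\beta-z^{1+\gamma}-A(z)|\le\omega L^{-3/4}\qquad(\tfrac12\le z\le2).$$

*Proof.* Choose $A$ so that the left side vanishes at both endpoints. We prove the upper bound using $G_+$. The lower bound follows in the same way from $G_-$, with the signs of the perturbations reversed.

**Step 1:** *Touching the trace.* Let $d(z)=(z-\frac12)(2-z)$ and $d_0=L^{-10}$. Let $K$ be a large constant, fixed before $\beta$ is taken small. On $I_1=\{d\ge d_0\}$ define
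$$\mu=\beta(z^{1+\gamma}+p),\qquad p=A+\frac{K\omega}L\log\frac d{d_0^2}+t,$$
where $t$ is chosen so that $\max_{I_1}(\lambda-\mu)=0$.

By (3.2), $\lambda/\beta-z^{1+\gamma}-A=O(L^{-5})$ where $d\le2d_0$. So the upper bound follows if $t<0$. Suppose $t\ge0$. Then $t\lesssim\omega$, and
$$\lambda\le\mu-\beta L^{-3}\quad\text{where }d_0\le d\le2d_0.\tag{3.6}$$
Hence $\lambda=\mu$ at an interior point of $I_2=\{d\ge2d_0\}$. With constants independent of $K$,
$$|p^{(k)}|\lesssim\frac\omega{d^k}\quad(k\le4),\qquad\frac{9K\omega}{8Ld^2}\le-p''\le\frac{9K\omega}{4Ld^2}.\tag{3.7}$$

**Step 2:** *Matching at $r_1=\beta^{1/20}$.* The function $V=F/\beta-z-\gamma Y$ solves $\mathcal LV=0$ and is $O(\omega)$. On $I_1$, its trace is at most $\nu=\mu/\beta-z-\gamma z\log z$.

For $z\in I_2$, apply Lemma 2.1(iii) on the half-disc of radius $d(z)/3$ centred at $(0,z)$. Combining the result with (2.5) and (3.2), we get at $r=r_1$
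$$f\le\mu-\tfrac12\mu''r^2\log r+\beta r^2\Big(\frac\gamma{4z}(1+2\log2z)+\frac{C\omega}{d^2}\Big).\tag{3.8}$$

The definition of $\gamma$ says that $1+2\gamma(1-L)=2\gamma\log2$. Hence
$$\begin{aligned}q[\beta z^{1+\gamma}]&=\frac{\beta(1+\gamma)z^{\gamma-1}}4\Big(2\gamma\big(1-L+(1+\gamma)\log z\big)+1+\gamma\Big)\\&=\frac{\beta\gamma}{4z}(1+2\log2z)+O(\beta\gamma^2).\end{aligned}$$
By (3.7),
$$q[\mu]-q[\beta z^{1+\gamma}]=\tfrac12\beta p''(\log\mu+1)+O\Big(\frac{\beta\omega}{d^2}\Big)\ge\Big(\frac K2-C\Big)\frac{\beta\omega}{d^2}.$$
For large $K$, (2.6) and (3.8) give $f<G_+[\mu]$ on $\{r_1\}\times I_2$.

**Step 3:** *Sliding.* On the two end faces of the tube $\{r\le r_1\}\times I_2$ we also have $f<G_+[\mu]$, by (3.6), (3.2) and Lemma 2.2.

Let $s\ge0$ be the least number with $f\le G_+[\mu+s]$ on the tube. Then $s\lesssim\beta$. Since $f=G_+[\mu]$ at a point of the axis, $f$ and $G_+[\mu+s]$ touch. The contact point is interior to the tube, viewed in $\mathbb R^5$. There $\mathcal N(G_+[\mu+s])\ge\mathcal N(f)=0$, contrary to Lemma 2.2. ∎

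## 4. Proof of the main theorems

Let $f$ be as in Proposition 3.3 and put $M(\rho)=\max_{\overline B_\rho}|f|=o(\rho)$. The results of Section 3 apply to $f(\rho x)/\rho$ for small $\rho$. We now write $\tau=|\log\rho|$.

### 4.1. The order of the singularity

**Proposition 4.1.** *There are $\ell\ge1$ and $c\ne0$ such that $f(\rho x)/M(\rho)\to cP_\ell(x)$ as $\rho\to0$, uniformly on bounded sets. In particular, $M(s\rho)/M(\rho)\to s^\ell$.*

*Proof.* **Step 1:** *Compactness.* Suppose $\rho_k\to0$ and $f(\rho_kx)/M(\rho_k)$ is bounded on $B_R$. Apply Proposition 3.5 on small half-discs along the axis, and interior estimates elsewhere. A subsequence converges uniformly on $\overline B_{R'}$, for every $R'<R$, to a solution $V$ of $\mathcal LV=0$.

By Proposition 3.5(ii), the trace of $V$ is affine. It vanishes at $0$. So $V$ is a multiple of $P_1$ plus a solution with zero trace, and Lemma 2.1(ii) applies to the latter.

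**Step 2:** *Growth dichotomy.* Fix an integer $n\ge0$ and put $\kappa=n+\frac12$. We claim that there is $R$ such that, for small $\rho$,
$$M(R\rho)\le R^\kappa M(\rho)\quad\Longrightarrow\quad M(\rho)\le R^\kappa M(\rho/R).$$
Otherwise Step 1 gives a limit $V$ with $|V|\le R^\kappa$ on $B_R$, $\sup_{B_1}|V|=1$ and $|V|\le R^{-\kappa}$ on $B_{1/R}$. Its Taylor polynomial $V_n$ of degree $n$ satisfies $|V-V_n|\le C_nR^{-1/2}|x|^{n+1}$. For large $R$ this forces $\sup_{B_1}|V_n|\ge\frac12$. Then $\sup_{B_{1/R}}|V|\ge c_nR^{-n}$, a contradiction.

Iterating the claim, one of the following holds for all small $\rho$ and all $s\le1$:
$$\text{(I)}\ \ M(s\rho)\lesssim s^\kappa M(\rho),\qquad\qquad\text{(II)}\ \ M(s\rho)\gtrsim s^\kappa M(\rho).$$

**Step 3:** *Conclusion.* For $n=0$, (II) fails because $M=o(\rho)$. For large $n$, (I) fails by Proposition A.1. Let $\ell$ be the least $n$ for which (II) holds.

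Every limit $V$ is then defined on the whole half-plane. It is $O(|x|^{\ell+1/2})$ at infinity and $O(|x|^{\ell-1/2})$ at $0$. Hence $V=\pm P_\ell/\sup_{B_1}|P_\ell|$. The sign is fixed by continuity in $\rho$. ∎

### 4.2. Proof of Theorem 1.2 for $\ell\ge2$

Write $M=M(\rho)$ and $\Lambda(\rho)=\max_{|z|\le\rho}|\lambda|$. Put $L=|\log(M(8\rho)/\rho)|$, so that $L\sim(\ell-1)\tau$. In the original variables, Proposition 3.5 provides $H_\rho=r^2h_\rho$ and $\mu_\rho$ with
$$|f-H_\rho|\lesssim\Lambda(4\rho)+M\tau^{-2}\quad\text{on }B_{4\rho},\tag{4.1}$$
$$L\mu_\rho''=-2h_\rho(0,\cdot),\qquad|\lambda-\mu_\rho|\lesssim\tau^{-1/4}\big(\Lambda(4\rho)+M/\tau\big)\quad\text{on }[-\rho,\rho].\tag{4.2}$$

For $\epsilon(\rho)=M(\rho)\tau^{-\alpha}$ we have $\epsilon(2\rho)/\epsilon(\rho)\to2^\ell$. Therefore
$$\sum_{k\ge0}2^{k(\ell-1)}\epsilon(2^{-k}\rho)+\sum_{1\le2^k\le\rho_0/\rho}2^{-k(\ell+1)}\epsilon(2^k\rho)\lesssim\epsilon(\rho).\tag{4.3}$$
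The first sum gives the following rule.

> **(S)** If $j<\ell$, $c(\rho)\to0$ and $|c(\rho)-c(\rho/2)|\rho^j\lesssim\epsilon(\rho)$, then $|c(\rho)|\rho^j\lesssim\epsilon(\rho)$.

**Step 1:** *Size of the trace.* Suppose $\Lambda\lesssim M\tau^{-\alpha}$ with $0\le\alpha\le\frac34$. By (4.2) and $\lambda(0)=0$,
$$\lambda(z)=c(\rho)z+O(M\tau^{-\alpha-1/4})\quad\text{on }[-\rho,\rho],\qquad c(\rho)=\lambda(\rho)/\rho.$$
By (S), $\Lambda\lesssim M\tau^{-\alpha-1/4}$. Starting from $\alpha=0$, four steps give $\Lambda\lesssim M/\tau$.

**Step 2:** *The outer profile.* By (4.1), $H_\rho-H_{2\rho}=O(M/\tau)$ on $B_{4\rho}$. Let $a_j(\rho)$ be the coefficient of $P_j$ in $H_\rho$. Then
$$|a_j(\rho)|\rho^j\lesssim M,\qquad|a_j(\rho)-a_j(\rho/2)|\rho^j\lesssim M/\tau.$$
For $j<\ell$, (S) gives $|a_j|\rho^j\lesssim M/\tau$.

For the part of degree greater than $\ell$, telescope $H_\rho$ over the scales $2^k\rho$ up to a fixed scale. By Lemma 2.1(ii), the $k$-th difference contributes $O(2^{-k(\ell+1)}\epsilon(2^k\rho))$ on $B_{4\rho}$, with $\alpha=1$. The term at the fixed scale obeys the same bound. By (4.3), with $a=a_\ell(\rho)$,
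$$|H_\rho-aP_\ell|+|f-aP_\ell|\lesssim M/\tau\quad\text{on }B_{4\rho}.\tag{4.4}$$

It follows that $|a|\rho^\ell\simeq M$, and that $a(\rho')/a(\rho)=1+O(1/\tau)$ for $\rho'\in[\rho/2,\rho]$. Hence $\log|a|=O(\log\tau)$ and $L=(\ell-1)\tau+O(\log\tau)$.

**Step 3:** *The trace.* By (4.4) and Lemma 2.1(ii), $h_\rho(0,z)=az^{\ell-2}+O(M\rho^{-2}/\tau)$ on $[-\rho,\rho]$. Put
$$\kappa(\rho)=-\frac{2a(\rho)}{\ell(\ell-1)^2\tau}.$$
Then (4.2) gives $\lambda(z)=c(\rho)z+\kappa z^\ell+O(M\tau^{-5/4})$ for a new $c(\rho)\to0$. Since $|\kappa(\rho)-\kappa(\rho/2)|\rho^\ell\lesssim M\tau^{-2}$, rule (S) removes the linear term:
$$\lambda(z)=\kappa z^\ell+O(M\tau^{-5/4})\quad\text{on }[-\rho,\rho].\tag{4.5}$$

**Step 4:** *The law of $a$.* By (3.2), (4.5) and Lemma 2.1(i),
$$f=\kappa\rho^\ell\widehat P_\ell(x/\rho)+\widetilde H_\rho+O(M\tau^{-5/4})\quad\text{on }B_\rho,$$
where $\mathcal L\widetilde H_\rho=0$ and $\widetilde H_\rho$ has zero trace. By (4.4), its $P_\ell$-coefficient is $\tilde a=a(1+O(1/\tau))$. By (2.4),
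$$\rho^\ell\widehat P_\ell(x/\rho)=\widehat P_\ell(x)+\tfrac12\ell(\ell-1)P_\ell\log\rho.$$
Comparing the scales $\rho$ and $\rho/2$, we find
$$\tilde a(\rho/2)=\tilde a(\rho)+\tfrac12\ell(\ell-1)\kappa\log2+O(|a|\tau^{-5/4})=\tilde a(\rho)\Big(1-\frac{\log2}{(\ell-1)\tau}+O(\tau^{-5/4})\Big).$$
So $\log|\tilde a|+\frac1{\ell-1}\log\tau$ has dyadic increments $O(\tau^{-5/4})$. Therefore
$$a=a_*\tau^{-1/(\ell-1)}\big(1+O(\tau^{-1/4})\big),\qquad a_*\ne0.$$
Together with (4.4) and (4.5), this proves (ii).

### 4.3. Proof of Theorem 1.2 for $\ell=1$

Changing the sign of $\varphi$ if necessary, we have $f(\rho x)/\lambda(\rho)\to z$ with $\lambda(\rho)>0$. Put $\beta=\lambda(\rho)/\rho$, and let $L=L(\rho)$ and $\gamma=\gamma(\rho)$ be as in Proposition 3.6. Then $L\to\infty$, and $L(s\rho)-L(\rho)\to0$ locally uniformly in $s>0$. Define
$$V_\rho(x)=\frac{f(\rho x)}{\lambda(\rho)}-z-\gamma Y,\qquad\omega(\rho)=\sup_{B_8}|V_\rho|+L^{-2}.$$
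We know that $\omega\to0$. In Steps 1 and 2 we assume $\omega\lesssim L^{-\alpha}$ for some $\alpha\in[0,2]$, and we set $\alpha'=\min(2,\alpha+\frac34)$.

**Step 1:** *The trace.* Apply Proposition 3.6 at scale $\rho$ to $f$ and to $\tilde f(r,z)=-f(r,-z)$, and divide by the value at $z=1$. For each sign we obtain a number $A(\rho)=O(\omega)$ with
$$\frac{\lambda(\pm\rho z)}{\lambda(\pm\rho)}=z^{1+\gamma}+A(\rho)(1-z)+O(L^{-\alpha-3/4})\qquad(\tfrac12\le z\le2).$$
The left sides at $(\rho,z=\frac12)$ and at $(\rho/2,z=2)$ have product $1$. Also $\gamma(\rho/2)-\gamma(\rho)=O(\omega L^{-2}+L^{-3})$. Hence
$$|A(\rho)|\le\tfrac23|A(\rho/2)|+CL^{-\alpha-3/4}.$$
Iterating toward $0$ gives $A=O(L^{-\alpha-3/4})$, that is,
$$\frac{\lambda(\pm\rho z)}{\lambda(\pm\rho)}=z^{1+\gamma}+O(L^{-\alpha-3/4})\qquad(\tfrac12\le z\le2).\tag{4.6}$$

This formula extends to $0<z\le4$ with error $O(L^{-\alpha'})$. For $z\simeq2^{-k}\ge L^{-4}$, iterating (4.6) gives a relative error $O((1+k^2)L^{-\alpha'})$, which the factor $z$ absorbs. For $z\le L^{-4}$, both sides are $O(z^{1/2})$.

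Define $c=c(\rho)$ by $\lambda(-\rho)=-(1+c)\lambda(\rho)$. Then $|c|\le\omega$, and the trace of $V_\rho-\frac c2(z-|x|)$ is $O(L^{-\alpha'})$ on $[-4,4]$.

**Step 2:** *Improved bound on $\omega$.* By (3.2) and Lemma 2.1,
$$V_\rho=\tfrac c2(z-|x|)+O\big(\omega|x|^2+L^{-\alpha'}\big)\quad\text{on }B_4.\tag{4.7}$$

We claim that $f-\tilde f$ has a zero on every small closed half-circle centred at $0$. If $f>\tilde f$ on one of them, then $f>\tilde f(r,z+t)$ there for small $t>0$. Lemma 3.1 gives $0=f(0)\ge-\lambda(-t)>0$, which is absurd. The case $f<\tilde f$ is symmetric.

So the even part of $V_\rho$ vanishes somewhere on $|x|=s$, and (4.7) yields $|c|\lesssim s\omega+L^{-\alpha'}/s$. Hence $|V_\rho|\lesssim s^2\omega+L^{-\alpha'}$ on $B_{8s}$. Using the scaling law of $Y$ and dividing by the value at $(0,s)$, we get
$$\omega(s\rho)\le Cs\,\omega(\rho)+C_sL^{-\alpha'}$$
for small $\rho$. Fix $s$ with $Cs\le\frac14$. Since $L(s\rho)/L(\rho)\to1$, iteration gives $\omega\lesssim L^{-\alpha'}$.

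**Step 3:** *Integration of the law.* Starting from $\alpha=0$, we reach $\alpha=2$ in three steps. Then (4.6) at $z=\frac12$ reads
$$L(\rho/2)-L(\rho)=\gamma\log2+O(L^{-11/4}).$$
For $\widetilde L=L+\log2-1=1/(2\gamma)$, this becomes
$$\widetilde L(\rho/2)^2-\widetilde L(\rho)^2=\log2+O(L^{-7/4}).$$
Summing gives first $\widetilde L^2\sim\tau$, and then $\widetilde L^2=\tau+O(\tau^{1/8})$. Hence
$$\frac{\lambda(\rho)}\rho=\frac2e\,e^{-\widetilde L}=\frac2e\,e^{-\sqrt\tau}\big(1+O(\tau^{-3/8})\big).$$
Since $\omega\lesssim L^{-2}$ and $\gamma\lesssim\tau^{-1/2}$, this proves (i).

Finally, for every $\ell$, we have $|\lambda(z)|\gtrsim M(\rho)/|\log b|$ with $\rho=|z|$ and $b=M(8\rho)/\rho$. So (3.2) gives $f(r,z)/\lambda(z)\to1$ uniformly for $r\le R|\lambda(z)|$. Theorem 1.2 is proved. ∎

### 4.4. Proof of Theorem 1.3

**Step 1:** *Ordering.* Let $\varphi^t,\varphi^{t'}$ be minimizers with $t<t'$. Their minimum and maximum are competitors for $\phi_t$ and $\phi_{t'}$, with the same total $\mathcal E$. So the minimum is a minimizer, and it is analytic. It coincides with one of the two functions on an open set, hence everywhere. The boundary values force $\varphi^t\le\varphi^{t'}$.

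**Step 2:** *Counting.* For each exceptional $t$, choose a minimizer $\varphi^t$ and a singular point $(0,z_t)$ of order $\ell\ge2$. By Theorem 1.2(ii), there are a small $\epsilon=\epsilon(\ell)$ and a rational $s>0$ such that, for $0<|z|<s$,

- $\lambda^t(z_t+z)$ has the sign of $-a_*z^\ell$;
- $f^t(\epsilon|z|,z_t+z)$ has the sign of $a_*z^\ell$.

Sort the exceptional $t$ by $\ell$, by $s$, by the sign of $a_*$, and by the multiple of $2\pi$ used in Theorem 1.2. There are countably many classes. It suffices to show that $|z_t-z_{t'}|\ge s$ whenever $t<t'$ lie in the same class. Put $\delta=z_{t'}-z_t$.

Suppose $0<|\delta|<s$. Since $f^t\le f^{t'}$, we have $\lambda^t(z_{t'})\le0\le\lambda^{t'}(z_t)$. This forces $\ell$ to be odd and $a_*\delta>0$. At the point $(\epsilon|\delta|/2,\ z_t+\delta/2)$ we then have $f^{t'}<0<f^t$, a contradiction.

Suppose $\delta=0$. The function $w=\varphi^{t'}-\varphi^t$ is nonnegative and not identically zero. By (1.2), $\Delta_5(w/r)\le0$ off the axis. The axis is polar in $\mathbb R^5$, so $w\gtrsim r$ near $(0,z_t)$. But Theorem 1.2(ii) gives $w(r,z_t)=o(r)$, again a contradiction.

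**Step 3:** *The example.* Comparison with $Q_{\pm2b}$ as in Step 1 gives $|f|\le2b$. The competitor $f=b(z+t)$ gives $\mathcal E\lesssim b^2|\log b|$.

Hence, on some vertical chord $r=\bar r\in[b^{2/3},b^{1/2}]$, we have $\int f_z^2\,dz\lesssim b^2$, and $f$ takes its boundary values at the ends. So $\pm f(\bar r,\pm z_1)\ge b/2$ for an absolute constant $z_1<1$.

If $u$ had no singular point, $\lambda$ would be continuous and nowhere zero on $(-1,1)$. But (3.2), rescaled around $(0,\pm z_1)$, gives $\pm\lambda(\pm z_1)>0$ for small $b$. ∎

## Appendix A. Finite order of vanishing

We use three classical facts.

- (Stoilow, see [AIM].) A nonconstant $K$-quasiregular map on a disc is a holomorphic function composed with a $K$-quasiconformal map onto the unit disc that sends the centre to $0$.
- (Mori, see [AIM].) After rescaling the first disc to unit size, that quasiconformal map and its inverse are Hölder continuous, with constants depending only on $K$.
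- (Cartwright, see [Ha, Chapter 2].) If $\sum c_j\zeta^j$ is at most $N$-valent in the unit disc, its modulus is at most $C_N(1-|\zeta|)^{-2N}\max_{j\le N}|c_j|$.

The reduction to divergence form by a positive multiplier follows [Al].

**Proposition A.1.** *In the setting of Proposition 3.3, there is $n$ such that $M(\rho)\gtrsim\rho^n$ for small $\rho$.*

*Proof.* **Step 1:** *Level sets.* Decrease $\rho_0$ slightly. By (2.2), $f$ is analytic on the closed half-circle $|x|=\rho_0$. It is not constant there, by the maximum principle. So it takes each value at most $N$ times on this half-circle.

By Sard's theorem, for almost every $c\neq0$ the set $\{f=c\}\cap B_{\rho_0}$ is a finite union of regular curves, which are closed or end transversally on the boundary. A closed curve, or an arc with both ends on the axis, would bound a region where $f\equiv c$. This is impossible by analyticity. So the level set consists of at most $N$ arcs.

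**Step 2:** *A conjugate function.* Write (2.2) in the plane as $\Delta f+X\cdot\nabla f=0$, with $X$ smooth in $B_{\rho_0}$. This operator has positive principal eigenvalue on smooth relatively compact subdomains, and so does its adjoint. Exhaustion and Harnack's inequality give $a>0$ with $\operatorname{div}(\nabla a-aX)=0$ in $B_{\rho_0}$.

Write $aX-\nabla a=\nabla^\perp\psi$. Then $a\nabla f-\psi\nabla^\perp f$ is divergence free. So there is $f^*$ with
$$\nabla f^*=a\nabla^\perp f+\psi\nabla f.$$
The function $f^*$ is strictly monotone on each arc of Step 1. Hence $f+if^*$ takes almost every value at most $N$ times.

**Step 3:** *Doubling.* Let $U_\rho$ be the disc with centre $x_\rho=(\rho,0)$ and radius $\rho/2$, and let $tU_\rho$ denote the concentric disc scaled by $t$. On a slightly larger disc, $|\nabla^kX|\lesssim\rho^{-1-k}$. Therefore $a\simeq a(x_\rho)$ and $|\psi-\psi(x_\rho)|\lesssim a(x_\rho)$ on $U_\rho$. The map
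$$G_\rho=f+i\,\frac{f^*-\psi(x_\rho)f}{a(x_\rho)}$$
is thus $K$-quasiregular on $U_\rho$, with $K$ independent of $\rho$, and $|\nabla G_\rho|\simeq|\nabla f|$. It is open, so by Step 2 it is at most $N$-valent.

The three facts above, Cauchy's estimates and the interior gradient estimate for $f$ give
$$\operatorname*{osc}_{\frac12U_\rho}f\lesssim\operatorname*{osc}_{\frac1{16}U_\rho}G_\rho\lesssim\rho\sup_{\frac1{16}U_\rho}|\nabla f|\lesssim\operatorname*{osc}_{\frac18U_\rho}f=:m(\rho).$$
Since $\frac18U_{11\rho/10}\subset\frac12U_\rho$, we obtain $m(11\rho/10)\le Cm(\rho)$. By analyticity $m>0$, so iteration gives $m(\rho)\gtrsim\rho^n$ for some $n$. Finally, $m(\rho)\le2M(2\rho)$. ∎
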